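\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amssymb}
\numberwithin{equation}{section}
\newtheorem{thrm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\newcommand{\CX}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RE}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\we}{\wedge}
\newcommand{\eps}{\varepsilon}
\newcommand{\minus}{\smallsetminus}
\let\phi=\varphi

\begin{document}

\title[Coassociative K3 fibrations]{Coassociative K3 fibrations of twisted and extra-twisted connected sums}
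\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every twisted or extra-twisted connected sum of two Lefschetz building blocks is fibred by coassociative K3 surfaces, once its fibres are small enough and its neck is long enough. The base is a 3-sphere or a lens space. The fibration is conjugate to the holomorphic model by a diffeomorphism of class $C^{1,\alpha}$, where $\alpha$ may be prescribed anywhere below $\sqrt5-2$. We first prove a stability theorem for fibrations whose nodes satisfy a spectral inequality, with a H\"older exponent which is sharp for closed $G_2$-structures. We then verify the inequality for the asymptotically cylindrical Calabi--Yau metrics used in the construction.
\end{abstract}

\maketitle

\section*{Introduction}

The fibres of a holomorphic map from a Calabi--Yau threefold to a curve minimize volume, whichever K\"ahler metric is chosen, and by the Morse lemma all non-degenerate critical points of such a map look alike. In the product of the threefold with a circle, the fibres become coassociative submanifolds in the sense of Harvey and Lawson~\cite{HL}. One may then ask whether they survive a deformation of the $G_2$-structure which destroys the complex structure. McLean's theory~\cite{McL} shows that the smooth fibres do. At a critical point the metric begins to matter: a quadric cone in a Hermitian vector space has a shape, and this shape governs the deformations of the singular fibre.

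The question arises for the twisted connected sums of Kovalev~\cite{K1}. These compact manifolds with holonomy $G_2$ are glued from two such products and carry an approximately coassociative K3 fibration over $S^3$. The main theorem of Kovalev's paper~\cite{K2} states that, for building blocks made from Fano threefolds and for a long neck, a $C^1$ diffeomorphism makes this fibration coassociative. The argument there uses a count of homogeneous Jacobi fields on the tangent cones at the nodes. This count holds for some quadric cones and not for others (see the end of \S\ref{blocks}), and the Ricci-flat metric which selects the cone is not explicit.

Lotay~\cite{Lo} related the stability of conical singularities to the spectrum of their links and applied this to the individual singular fibres. Englebert~\cite{E} proved that non-degenerate Cayley fibrations persist under deformation if their conical singularities satisfy conditions on the critical rates. He applied this to twisted connected sums to obtain compact manifolds with holonomy $G_2$ and coassociative fibrations. This is the strongest earlier result that we know. Its statement does not address the differentiability of the new fibration at the singular fibres. The K3 fibrations of the extra-twisted connected sums of~\cite{CGN,GNZ} are described in~\cite{GNZ} as candidates for such a perturbation.

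In this paper we construct coassociative fibrations for all twisted and extra-twisted gluings of Lefschetz blocks, with no assumption on the tangent cones, by taking the K3 fibres small. Their size is a free parameter of the gluing. Thus each of the resulting deformation classes of $G_2$-manifolds contains an open set of fibred metrics. The blocks may come from Fano or semi-Fano threefolds, or carry cyclic symmetries. The conjugating diffeomorphism is $C^{1,\alpha}$, is exponentially close to the identity in that norm, and is $C^{1,1}$ away from the critical curves. We also identify the optimal H\"older exponent in the underlying stability theorem. At a size of fibre fixed in advance, our result is conditional on a spectral inequality at the nodes. We do not prove the statement of~\cite{K2} for every size.

The control of the tangent cones rests on the picture, due to Y.~Li~\cite{Li1,Li2}, that a collapsing Calabi--Yau metric is modelled at a node on a certain complete metric on~$\CX^3$. Li proved this by gluing for compact threefolds, and Liang~\cite{Lia} extended the gluing to the complement of a nodal fibre. We need the complement of a smooth fibre, and we give a proof by a priori estimates.

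After two preparatory sections we state the result in \S\ref{main} and reduce it to Theorems~A and~B. Theorem~A, on stability, occupies \S\S\ref{linear}--\ref{nbhd}. It follows the plan of~\cite{K2} in moving the singular fibres first. The new step is to move their first-order neighbourhoods as well. Theorem~B, on the shape of the nodes, is proved in \S\ref{shape}, and \S\ref{sharp} deals with the H\"older exponent.

\section{$G_2$-structures and coassociative submanifolds}\label{synopsis}

We refer to~\cite{J} for background. Let $\phi$ be a closed $G_2$-structure on a 7-manifold. A 4-dimensional submanifold $X$ is \emph{coassociative} if $\phi|_X=0$. If $\phi$ is torsion-free, then $X$ is calibrated by $*\phi$ and so is minimal. For a small vector field $V$ along a submanifold $X$, put
\[
F(V,\phi)=(\exp V)^*\phi|_X ,
\]
where $\exp$ refers to any auxiliary metric. This is a closed 3-form on~$X$.

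\begin{thrm}[\cite{McL}]\label{mclean}
If $X$ is coassociative, then $V\mapsto(V\lrcorner\phi)|_X$ identifies the normal bundle of $X$ with the bundle of self-dual 2-forms. The derivative of $F$ at $V=0$ is the overdetermined elliptic operator $DV=d(V\lrcorner\phi)|_X$.
\end{thrm}

If $X$ is diffeomorphic to a K3 surface, Hodge theory shows that $D$ maps normal fields onto the closed 3-forms, with a 3-dimensional kernel.

A Calabi--Yau threefold $(W,\omega,\Omega)$ defines a torsion-free structure
\[
\phi_0=\omega\we d\theta+\im\Omega
\]
on $W\times S^1$. Let $f$ be a holomorphic function on $W$, with fibres $X_t$. Write $\Omega=df\we\Omega_t$, so that $\Omega_t$ is a holomorphic volume form on the smooth part of~$X_t$. Each $X_t\times\{\theta\}$ is coassociative, and
\begin{equation}\label{ag}
(V\lrcorner\phi_0)|_{X_t}=a\,\omega+\im(g\,\Omega_t),\qquad a=d\theta(V),\quad g=df(V).
\end{equation}
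The equation $DV=0$ is therefore
\begin{equation}\label{jacobi}
\p a\we\omega+\tfrac1{2i}\,\bar\p g\we\Omega_t=0 .
\end{equation}
Applying $\bar\p$ shows that $a$ is harmonic. If $a$ is constant, then $g$ is holomorphic.

\section{From Lefschetz blocks to the approximating fibrations}\label{blocks}

A \emph{block} is a compact K\"ahler threefold $Z$ with a holomorphic map $f:Z\to\CP^1$ whose fibre $S=f^{-1}(\infty)$ is a smooth anticanonical K3 surface. It comes with a finite cyclic group $\Gamma$ of automorphisms, possibly trivial, which fixes $S$ pointwise and acts faithfully on $\CP^1$ by rotations. We call it a \emph{Lefschetz block} if the critical points of $f$ are non-degenerate, their critical values are distinct, and $\Gamma$ permutes these values freely. The critical points are called \emph{nodes}.

The blocks considered in~\cite[\S2]{K2} are of this kind. So are many semi-Fano blocks~\cite{CHNP}.

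\begin{prop}
Let $Y$ be a smooth projective threefold whose anticanonical map is an embedding, or a small resolution of a threefold $Y'$ with only ordinary double points. Let $S\in|-K_Y|$ be smooth. Blowing up the base curve of a generic pencil containing $S$ gives a Lefschetz block.
\end{prop}

\begin{proof}
The base curve is smooth by Bertini's theorem. A member of $|-K_Y|$ is singular on an exceptional curve only if the corresponding hyperplane contains the double point and is tangent to its tangent cone. This is a condition of codimension two. The other singular members lie in the dual variety of~$Y'$. If this is a hypersurface, then by biduality its generic point is a hyperplane section with just one singularity, an ordinary double point. So the members with worse singularities form a closed set of codimension at least two, and a generic line through $[S]$ misses it.
\end{proof}

For an example with $\Gamma$ of order two, take the double solid $y^2=F_4(x)$ over $\CP^3$ and $f=F_2(x)/y$, where $F_d$ is a generic form of degree~$d$. The singular fibres correspond to the critical values of the Morse function $F_4/F_2^2$.

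We recall the gluing construction from \cite{K1,CHNP,CGN} and \cite[\S1]{GNZ}. Put $W=Z\minus S$, and let $\Omega$ be a holomorphic volume form on $W$ with a simple pole along~$S$. Fix an invariant K\"ahler class on $Z$ and a positive multiple $\mu$ of $i\Omega\we\bar\Omega$. By \cite[Theorems D and E]{HHN}, for each $L>0$ the restriction of this class to $W$ contains a unique asymptotically cylindrical K\"ahler form $\omega_L$ with
\[
\omega_L^3=L^2\mu .
\]
Its cross-section at infinity is the product of the Ricci-flat K3 surface $S$ with a circle whose length is proportional to~$L$.

Take two blocks $Z_\pm$ and the 7-manifolds $(W_\pm\times S^1)/\Gamma_\pm$, where $\Gamma_\pm$ rotates the circle freely. Their cross-sections are products of $S_\pm$ with flat tori. \emph{Gluing data} consist of an isometry of the tori and a hyper-K\"ahler rotation $S_+\to S_-$ which together identify the asymptotic $G_2$-structures, with a gluing angle not in $\pi\mathbb Z$. The sum is \emph{twisted} if $\Gamma_\pm$ are trivial and the circles are interchanged, and \emph{extra-twisted} in general. Multiplying the lengths of all four circles by $L$ gives new gluing data. We fix the data up to this scaling. Up to a homothety, large $L$ means small K3 fibres.

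Truncating the ends and identifying them gives a compact manifold $M=M_{L,T}$, with a neck of length about $2T$ and a closed $G_2$-structure~$\phi_T$. This equals $\phi_0$ on each side away from the middle of the neck. There it is obtained by cutting off a primitive of the difference between $\phi_0$ and its limit.

\begin{thrm}[{\cite[Theorem 5.34]{K1}, \cite[Theorem 2.1]{CGN}}]\label{glue}
For each $L$ there is $\lambda>0$ such that, for all large $T$, the class of $\phi_T$ contains a torsion-free $G_2$-structure $\tilde\phi_T$ with $\|\tilde\phi_T-\phi_T\|_{C^k}\le C_ke^{-\lambda T}$ for every~$k$.
\end{thrm}

The holonomy of $\tilde\phi_T$ is $G_2$, as $\pi_1(M)$ is finite. As in~\cite{K2}, we use cylindrical coordinates in which $f_\pm$ are the projections onto the cylinder. The maps $f_\pm\times\id$ then combine to give a map
\[
\tau:M\to B .
\]
Here $B$ is a union of two solid tori, so it is a lens space, and it is $S^3$ in the twisted case. The cut-off function is constant on the fibres of $\tau$, so $\phi_T$ vanishes on them. The critical values of $\tau$ form a link in~$B$.

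Let $p$ be a node. The Hessian of $f$ defines a quadric cone in the Hermitian space $(T_pW,\omega_L)$. Let $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of the Laplacian on its link, and define $\gamma(p)>0$ by
\[
\gamma(p)\bigl(\gamma(p)+2\bigr)=\lambda_7 .
\]
It depends continuously on the Hermitian form and is unchanged by rescaling it. The real linear functions give six eigenfunctions with eigenvalue~3. We call $p$ \emph{wide} if $\gamma(p)>1$. In that case the homogeneous harmonic functions on the cone with degrees in $(-3,\gamma(p))$ are the constants, the linear functions, and the multiples of the inverse square of the distance to the vertex. We call $p$ \emph{round} if the cone is $z_1^2+z_2^2+z_3^2=0$ in unitary coordinates.

\begin{lemma}\label{round}
We have $\gamma(p)\le\sqrt5-1$, with equality if $p$ is round.
\end{lemma}

\begin{proof}
The link is a circle bundle over a conic of area $2\pi$, and eigenfunctions of the conic lift to eigenfunctions of the link. By Hersch's inequality~\cite{He}, the first positive eigenvalue of the conic is at most~4. Hence $\lambda_7\le4$.

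In the round case the link is $SO(3)$. Its Laplacian is $-(2E_1^2+2E_2^2+E_3^2)$, where $E_j$ are the standard left-invariant fields. The eigenvalues are $2j(j+1)-m^2$, for integers $|m|\le j$, each pair $(j,m)$ contributing multiplicity $2j+1$. So $\lambda_1=\dots=\lambda_6=3$ and $\lambda_7=4$.
\end{proof}

\begin{remark}
Not every quadric cone is wide. As $s\to0$, the conic $z_1z_2=sz_3^2$ degenerates to a pair of lines, and truncations of $\log|z_1/z_2|$ show that its first eigenvalue tends to zero. The cone then has a circle-invariant harmonic function $a$ of some degree $\nu\in(0,1)$. With $r$ the distance to the vertex, the closed form $d\bigl((1+\nu)a\,d^cr^2-r^2d^ca\bigr)$ is self-dual and non-zero. This Jacobi field is absent from the count in \cite[\S5]{K2}.
\end{remark}

\section{The existence theorem for coassociative fibrations}\label{main}

Let $\gamma_L$ be the least of the numbers $\gamma(p)$ over the nodes of the two blocks at scale~$L$.

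\begin{mainthm}
Let $M=M_{L,T}$ be a twisted or extra-twisted connected sum of two Lefschetz blocks.

\emph{(i)} We have $\gamma_L\to\sqrt5-1$ as $L\to\infty$. In particular, all nodes are wide for every sufficiently large~$L$.

\emph{(ii)} Suppose that $\gamma_L>1$, and let $0<\alpha<\gamma_L-1$. For every sufficiently large $T$ there is a $C^{1,\alpha}$ diffeomorphism $h_T$ of $M$, with
\[
\|h_T-\id\|_{C^{1,\alpha}}\le Ce^{-\lambda T},
\]
such that all fibres of $\tau\circ h_T:M\to B$ are coassociative and calibrated by $*\tilde\phi_T$. The map $h_T^{-1}$ is smooth off the singular fibres of $\tau$ and locally $C^{1,1}$ off the critical points of~$\tau$.

\emph{(iii)} With $L$ and $\alpha$ as in \emph{(ii)}, there are $N,\eps_0,C$, independent of large $T$, with the following property. For every smooth closed $G_2$-structure $\phi$ with $\eps=\|\phi-\phi_T\|_{C^N}<\eps_0$ there is a diffeomorphism $h$, of the same regularity, such that $\|h-\id\|_{C^{1,\alpha}}\le C\eps$ and $\phi$ vanishes on the fibres of $\tau\circ h$.
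\end{mainthm}

\begin{remarks}
(1) The smooth fibres of $\tau\circ h_T$ are K3 surfaces, each singular fibre has one ordinary double point, and the discriminant is the same link as for~$\tau$. By (iii), the fibred metrics fill an open subset of the moduli space of torsion-free structures.

(2) The range of $\alpha$ in (iii) cannot be extended beyond $\gamma_L-1$; see Proposition~\ref{sharpness}. So for closed $G_2$-structures the perturbed fibration need not be a smooth Kovalev--Lefschetz fibration in the sense of Donaldson~\cite{D}. We do not know whether the exponent is sharp for $\tilde\phi_T$ itself.
\end{remarks}

The proof falls into two parts. In the first, $U=f^{-1}(\Delta)$ is the preimage of a small disc containing one critical value, which we take to be~0, and $p\in X_0$ is the node. We fix a Calabi--Yau structure on a neighbourhood of the closure of~$U$, and norms of forms are taken over such a neighbourhood.

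\begin{thmA}
Let $p$ be wide and $0<\alpha<\gamma(p)-1$. There are $N,\eps_0,C$ such that, for each smooth closed 3-form $\phi$ with $\eps=\|\phi-\phi_0\|_{C^N}<\eps_0$, there is a vector field $V$ on $U\times S^1$ with these properties.

\emph{(i)} $(\exp V)^*\phi$ vanishes on every fibre $X_t\times\{\theta\}$.

\emph{(ii)} $\|V\|_{C^{1,\alpha}}\le C\eps$, and $V$ is locally $C^{1,1}$ off $\{p\}\times S^1$.

\emph{(iii)} $V$ is smooth off $X_0\times S^1$, and its $C^6$ norm is $O(\eps)$ on each compact set disjoint from $X_0\times S^1$.
\end{thmA}

\begin{thmB}
Let $p$ be a node of a Lefschetz block. As $L\to\infty$, the Hermitian forms $\omega_L(p)$, suitably rescaled, converge to one for which $p$ is round.
\end{thmB}

\begin{proof}[Proof of the Main Theorem, assuming Theorems A and B]
Clause (i) follows from Theorem~B and Lemma~\ref{round}. Clause (ii) follows from (iii) and Theorem~\ref{glue}.

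For (iii), note that each circle of singular fibres has a neighbourhood $U\times S^1$ in $M$ on which $\phi_T=\phi_0$. Multiply the fields given by Theorem~A by cut-off functions of $t$ equal to 1 near $t=0$, and exponentiate. This gives a $C^{1,\alpha}$ diffeomorphism $h_1$ of $M$ such that $h_1^*\phi$ vanishes on all fibres in a fixed neighbourhood of the singular ones. Outside a smaller neighbourhood, $h_1^*\phi$ is smooth and differs from $\phi_T$ by $O(\eps)$ in~$C^5$.

The fibres outside the smaller neighbourhood are smooth and $\phi_T$-coassociative. Their geometry, and that of $\tau$ near them, is bounded independently of~$T$. So $D$ has a uniformly bounded inverse on the $L^2$-orthogonal complement of its kernel. The implicit function theorem gives, on each such fibre, a unique small normal field $u$ in this complement with $F(u,h_1^*\phi)=0$. It depends smoothly on the fibre and is $O(\eps)$ in $C^2$ on the total space. By uniqueness it vanishes on fibres where $h_1^*\phi$ already vanishes. Extend $u$ by zero and put $h^{-1}=h_1\circ\exp u$.
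\end{proof}

\section{Linear analysis on the nodal fibre and its smoothings}\label{linear}

Throughout \S\S\ref{linear}--\ref{nbhd} we assume the hypotheses of Theorem~A and write $\gamma=\gamma(p)$. By Lemma~\ref{round}, $\alpha<\frac12$. Put $U'=U\minus\{p\}$ and $X_0'=X_0\minus\{p\}$.

Choose holomorphic coordinates near $p$ in which $f=z_1^2+z_2^2+z_3^2$. Near $p$ the fibre $X_t$ coincides with the quadric $Q_t=\{\sum z_j^2=t\}$. Let $r$ be a smooth positive function on $U'$ equal to $|z|$ near~$p$. Then $|t|\le Cr^2$ on~$X_t$. Let $\chi$ be a cut-off function supported in the chart and equal to 1 near~$p$. We take the auxiliary metric to be a product and Euclidean near $p$, so that $\exp V=\id+V$ there.

Choose a section $s:\Delta\to U'$ of~$f$. Choose vector fields $\xi_1,\xi_2$ on $U'$, tangent to $s(\Delta)$, with $df(\xi_1)=1$ and $df(\xi_2)=i$, and equal near $p$ to $\bar z/2|z|^2$ and $i\bar z/2|z|^2$. A field
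\[
v=v_0\,\p_\theta+v_1\,r\xi_1+v_2\,r\xi_2
\]
will be called \emph{transverse} and regarded as an $\RE^3$-valued function. Every vector field along a fibre is the sum of a transverse field and a tangent field, and $D$ annihilates the latter.

On $U'$, or on a fibre, $C^k_\nu$ denotes the space of tensors $u$ with $|\nabla^ju|\le Cr^{\nu-j}$ for $j\le k$, together with the corresponding scale-invariant bound on the H\"older seminorm of exponent $\frac12$ of $\nabla^ku$. The norm is written $\|u\|_{k,\nu}$. After rescaling to unit size, the pieces of the fibres on which $r$ is comparable to a given number have uniformly bounded geometry. Hence Schauder estimates hold in these norms uniformly in~$t$.

Let $D_0$ be the operator $D$ of the cone $Q_0$ for the constant form $\phi_0(p)$. On $X_0'$ the coefficients of $D$ and $D_0$ differ by $O(r)$. We write $P$ for a vector in $\RE^7=\CX^3\oplus\RE$, and $A$ for a real linear map $\CX^3\to\RE^7$.

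\begin{lemma}\label{cone}
The elliptic operator $(u,v)\mapsto du+*D_0v$, acting on a function and a transverse field, has only integer indicial roots in the strip $-3<\operatorname{Re}\nu<\gamma$. The corresponding solutions with $u=0$ contain no logarithms and have degree $-1$, $0$ or~$1$. They are, respectively, combinations of $\xi_1,\xi_2$ and transverse parts of fields $P$ and~$Az$.
\end{lemma}

\begin{proof}
Consider a solution which is a power of $r$ times a polynomial in $\log r$. Then $u$ and the self-dual form~\eqref{ag} are harmonic. As $\omega$ is parallel, $a$ is harmonic. Since $p$ is wide, $u$ and $a$ vanish unless the degree is $-2$, $0$ or~$1$, and they contain no logarithms. If both vanish, $g$ is holomorphic on $Q_0\minus\{0\}$. By Hartogs' theorem on the double cover $\CX^2$, it is then a polynomial in $z$, of degree $\nu+1\in\{0,1,2\}$. Such polynomials are the functions $df(V)$, for $V$ a combination of the $\xi_j$, a constant field or a complex linear field.

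It remains to consider $u=0$ and $a\ne0$. By~\eqref{jacobi}, $\p a\we\omega$ is exact. So $a$ has zero flux through the link, which excludes degree $-2$. In degree 0 we subtract a multiple of $\p_\theta$ to make $a=0$. In degree 1 we subtract an element of the Lie algebra of the stabilizer of $\phi_0(p)$. Every linear function $a$ can be removed in this way, because $G_2$ is transitive on~$S^6$.
\end{proof}

The theory of Lockhart and McOwen~\cite{LM}, applied to this elliptic operator, now gives the following rule. Let $-3<\nu<\nu'<\gamma$ be non-integers with $\nu'\le\nu+1$.
\begin{equation}\label{improve}
\parbox{0.84\textwidth}{If $v\in C^k_\nu(X_0')$ and $Dv\in C^{k-1}_{\nu'-1}$, then $v$ differs from an element of $C^k_{\nu'}$ by $\chi$ times a homogeneous solution of $D_0v=0$ with degree in $(\nu,\nu')$, if there is one.}
\end{equation}
The condition $\nu'\le\nu+1$ allows $(D-D_0)v$ to be absorbed into the right-hand side.

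Let $\mathcal E^k$ be the Banach space of triples $(P,A,v)$, with $v\in C^k_{1+\alpha}(X_0')$ transverse. A triple stands for the field $\chi(P+Az)+v$. Let $\mathcal F^{k-1}$ be the Banach space of closed 3-forms on $X_0'$ of the form $\chi c+\sigma$, where $c$ is the restriction of a constant 3-form on $\CX^3$ and $\sigma\in C^{k-1}_\alpha$.

\begin{prop}\label{nodal}
\emph{(i)} A transverse field $v\in C^k_{\alpha-3}(X_0')$ with $Dv=0$ is a linear combination of $\p_\theta,\xi_1,\xi_2$.

\emph{(ii)} $D$ maps $C^k_{\alpha-1}(X_0')$ onto the closed forms in $C^{k-1}_{\alpha-2}$.

\emph{(iii)} $D$ maps $\mathcal E^k$ onto $\mathcal F^{k-1}$.

In \emph{(ii)} and \emph{(iii)} there are bounded right inverses.
\end{prop}

\begin{proof}
(i) The fields $\p_\theta,\xi_1,\xi_2$ solve $Dv=0$ on all of $X_0'$. Subtracting a combination of the $\xi_j$ and using~\eqref{improve} three times, we find that $v$ is bounded. Then $a$ is a bounded harmonic function on $X_0'$, so it is constant. Hence $g$ is holomorphic on $X_0'$. It extends over $p$ and is constant.

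(ii) Let $\sigma\in C^{k-1}_{\alpha-2}$ be closed. Integration along rays from $p$ gives a primitive near $p$ which is $O(r^{\alpha-1})$. The manifold $X_0'$ is the complement of a $(-2)$-sphere in a K3 surface, so $H^3_c(X_0';\RE)\cong H_1(X_0';\RE)=0$. Therefore $\sigma$ has a global primitive in~$L^2$. Let $\psi$ be the primitive of least $L^2$ norm. It is coclosed, so $\psi+*\psi$ is a self-dual primitive in~$L^2$. By interior estimates, the corresponding transverse field $v$ is $O(r^{-2})$. Apply~\eqref{improve} with the successive rates $-\frac52$, $-\frac32$, $\alpha-1$, and subtract a combination of the~$\xi_j$. This gives a solution in $C^k_{\alpha-1}$.

(iii) The $GL(7,\RE)$-orbit of $\phi_0(p)$ is open. So every constant 3-form on $\CX^3$ is the constant part of $D(\chi Az)$ for some $A$, and it suffices to solve $Dv=\sigma$ for closed $\sigma\in C^{k-1}_\alpha$. Take the solution from (ii). By~\eqref{improve} it is the transverse part of some $\chi P$, modulo~$C^k_\alpha$. Choose $A$ so that $D(\chi(P+Az))$ has no constant part, and subtract the transverse part of this field. The remainder lies in $C^k_\alpha$ and its image under $D$ lies in $C^{k-1}_\alpha$. One more use of~\eqref{improve} shows that it is the transverse part of some $\chi A'z$, modulo $C^k_{1+\alpha}$.

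The kernels are finite-dimensional by (i), so the right inverses exist.
\end{proof}

\begin{prop}\label{uniform}
There is $C$ such that, for all $t\in\Delta\minus\{0\}$ and all transverse fields $v$ on $X_t$ with $v(s(t))=0$,
\[
\|v\|_{2,\alpha-3}\le C\|Dv\|_{1,\alpha-4}.
\]
Every closed 3-form on $X_t$ of class $C^{1,1/2}$ is $Dv$ for such a~$v$.
\end{prop}

\begin{proof}
The kernel of $D$ on $X_t$ is spanned by $\p_\theta,\xi_1,\xi_2$, which are independent at $s(t)$. This gives the last assertion, and the estimate for $t$ bounded away from zero.

If the estimate fails, the Schauder estimates provide $t_n\to0$ and fields $v_n$ with $\|Dv_n\|_{1,\alpha-4}\to0$ and $\max r^{3-\alpha}|v_n|=1$. Let the maximum be attained at~$x_n$. If $r(x_n)$ is bounded below, a subsequence converges to a non-zero solution on $X_0'$ which vanishes at $s(0)$. This contradicts Proposition~\ref{nodal}(i).

Otherwise rescale by $r(x_n)$. A subsequence converges to a non-zero solution of~\eqref{jacobi} on some $Q_{t'}\minus\{0\}$, for the constant structure $\phi_0(p)$, with $|a|\le Cr^{\alpha-3}$ and $|g|\le Cr^{\alpha-2}$. If $t'\neq0$, then $a=0$ by the maximum principle. If $t'=0$, then $a=0$ by separation of variables, since no homogeneous harmonic function has degree $\alpha-3$. In both cases $g$ extends holomorphically to $Q_{t'}$ and tends to zero at infinity. So $g=0$, a contradiction.
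\end{proof}

\section{Perturbing the singular fibres}\label{singular}

From now on $F(V,\phi)$ denotes the restriction of $(\exp V)^*\phi$ to all the fibres at once. The Lie derivatives along $\xi_1,\xi_2$ act on such fibrewise forms and preserve closedness. We fix a large integer $k$, and take $N$ large compared with~$k$. Write $\phi_\theta$ for the translate of $\phi$ by $\theta\in S^1$.

\begin{prop}\label{firstorder}
For closed $\phi$ near $\phi_0$ in $C^N$, there is a field $V'=\chi(P+Az)+v'$ along $U\times\{0\}$, with $v'\in C^k_{1+\alpha}(U')$ transverse, such that $e=F(V',\phi)$ lies in $C^{k-1}_\alpha(U')$ and vanishes on $X_0'$ together with its first derivatives. The data $(P,A,v')$ and $e$ are $C^k$ functions of $\phi$ and vanish at~$\phi_0$. If $\phi$ is smooth, the fields $V'(\phi_\theta)$ form a smooth field on $U'\times S^1$.
\end{prop}

We need an algebraic fact.

\begin{lemma}\label{constant}
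A constant real 3-form $c$ on $\CX^3$ which vanishes on $Q_0$ vanishes on every~$Q_t$.
\end{lemma}

\begin{proof}
The form $c$ vanishes on the kernel of a complex linear form $\zeta$ precisely when $c\we\zeta\we\bar\zeta=0$. By hypothesis this holds for $\zeta$ in the dual cone, which is irreducible. The expression $c\we\zeta\we\bar\zeta'$ is holomorphic in $\zeta$ and antiholomorphic in~$\zeta'$. It vanishes on the diagonal, so it vanishes for all pairs in the dual cone. This cone spans the dual space, so $c$ vanishes on every complex hyperplane.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{firstorder}]
Let $V=\chi(P+Az)+v$, with $v$ of rate $1+\alpha$, on $X_0'$ or on~$U'$. Near $p$, the form $F(V,\phi)$ is the restriction to the fibres of
\begin{equation}\label{expand}
(1+A+dv)^*\phi(P+z+Az+v)=c+O(r^\alpha),\qquad c=(1+A)^*\phi(P).
\end{equation}
To see this, write $\phi(P+y)=\phi(P)+\int_0^1\nabla_y\phi(P+uy)\,du$ with $y=z+Az+v=O(r)$. The same formula shows that the remainder has rate $\alpha$, with one derivative fewer than $v$, and that it is a $C^k$ function of $(P,A,v,\phi)$.

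Thus $F$ is a $C^k$ map from a neighbourhood of $(0,\phi_0)$ in $\mathcal E^{k+1}\times\{\text{closed }\phi\}$ to~$\mathcal F^k$. By Proposition~\ref{nodal}(iii) and the implicit function theorem, there is $V^0=\chi(P+Az)+v^0$, depending on $\phi$ in a $C^k$ way and vanishing at $\phi_0$, with $F(V^0,\phi)=0$ on~$X_0'$. By~\eqref{expand}, $c$ vanishes on~$Q_0$. By Lemma~\ref{constant}, it vanishes on all~$Q_t$.

Choose a retraction $\Pi$ of a region $\{|t|<c_0r^2\}$ onto $X_0'$ which commutes with dilations near~$p$. Let $\kappa$ be a cut-off function of $|t|/r^2$, supported in this region and equal to 1 near zero. Then $Ev=\kappa\cdot(v\circ\Pi)$ is a bounded extension operator $C^j_\nu(X_0')\to C^j_\nu(U')$ for all $j,\nu$. Put
\[
e^0=F\bigl(\chi(P+Az)+Ev^0,\phi\bigr).
\]
The term $c$ in~\eqref{expand} contributes nothing on any fibre, so $e^0\in C^k_\alpha(U')$. Also $e^0=0$ on~$X_0'$.

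Write $t=t_1+it_2$, and seek $v'$ in the form
\[
v'=Ev^0+t_1Ev^1+t_2Ev^2,\qquad v^1,v^2\in C^k_{\alpha-1}(X_0').
\]
This has rate $1+\alpha$, so $e\in C^{k-1}_\alpha(U')$ for the same reason as before. Since $t_j$ is constant on fibres,
\[
\mathcal L_{\xi_j}e=\mathcal L_{\xi_j}e^0+D_{V^0}v^j\qquad\text{on }X_0',
\]
where $D_{V^0}$ is the derivative of $F(\cdot,\phi)$ at~$V^0$. The first term on the right is a closed form in $C^{k-1}_{\alpha-2}$. The operator $D_{V^0}$ takes values in closed forms, and differs from $D$ by $O(\eps)$ as a map $C^k_{\alpha-1}\to C^{k-1}_{\alpha-2}$. By Proposition~\ref{nodal}(ii) and a Neumann series, we can choose $v^j$ to make the right-hand side vanish, with $C^k$ dependence on~$\phi$.

If $\phi$ is smooth, then $\phi_\theta$ is a smooth curve in every $C^{N'}$, so the solutions depend smoothly on~$\theta$. The fields $v^0,v^1,v^2$ satisfy overdetermined elliptic equations on $X_0'$, and elliptic regularity gives the last assertion.
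\end{proof}

\section{A neighbourhood of the singular fibres}\label{nbhd}

\begin{proof}[Proof of Theorem A]
Apply Proposition~\ref{firstorder} to $\phi_\theta$ for each~$\theta$. The resulting $P,A,v',e$ are $O(\eps)$ in the norms stated there, and so are their $\theta$-derivatives of order at most~$k$. Let $\xi$ stand for either $\xi_1$ or~$\xi_2$. We claim that
\begin{equation}\label{error}
\|\mathcal L_\xi^{\,l}e\|_{C^1_{\alpha-4}(X_t)}\le C\eps|t|^{2-l},\qquad l=0,1,2.
\end{equation}
Each derivative along $\xi$ lowers the rate by two, so $\mathcal L_\xi^{\,l}e$ has rate $\alpha-2l$. This gives~\eqref{error} where $|t|$ is comparable to~$r^2$. Elsewhere it follows from Taylor's formula along the flow lines of $\xi$ starting on $X_0'$, since $e$ vanishes there to second order. The $\theta$-derivatives of $e$ satisfy the same estimate.

For $t\ne0$ we solve $F(V'+u,\phi_\theta)=0$ on $X_t$, for a transverse field $u$ with $u(s(t))=0$. Put $Ju=(u/r,\nabla u)$, with the derivative taken along the fibre. On a ball of radius comparable to $r$, rescaled to unit size, the equation reads
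\begin{equation}\label{nonlinear}
e+\mathcal N(x,\theta;Ju)=0 .
\end{equation}
Here $\mathcal N(x,\theta;0)=0$, and $\mathcal N$ is bounded with several derivatives, uniformly in the ball. Its part linear in $Ju$ is $Du+O(\eps)Ju$. As $r\ge c|t|^{1/2}$ on $X_t$, we have
\[
\|Ju\|_{1,0}\le C|t|^{\alpha/2-2}\|u\|_{2,\alpha-3}.
\]
So on a ball of radius $C\eps|t|^2$ in $C^2_{\alpha-3}(X_t)$, the map $u\mapsto\mathcal N(Ju)-Du$ to $C^1_{\alpha-4}$ has Lipschitz constant $O(\eps)$. It takes values in closed forms. By Proposition~\ref{uniform}, estimate~\eqref{error} and the contraction principle, there is a unique solution with
\[
\|u\|_{2,\alpha-3}\le C\eps|t|^2 ,
\]
provided that $\eps$ is below a bound independent of $t$ and~$\theta$. By the implicit function theorem and elliptic regularity, $u$ is smooth on the complement of $X_0\times S^1$, and it is $O(\eps)$ in $C^6$ on compact subsets of it. Put $V=V'+u$, with $u=0$ on $X_0\times S^1$. This proves (i) and (iii).

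For (ii), we differentiate~\eqref{nonlinear} along~$\xi$. In the rescaled coordinates $\xi$ has size $r^{-2}$, and its commutator with a field tangent to the fibres is again tangent to them. Let $\tilde D$ be the linearization at the solution. It differs from $D$ by $O(\eps)$, so it obeys the estimate of Proposition~\ref{uniform}. We obtain
\begin{align*}
\tilde D(\xi u)&=-\mathcal L_\xi e+O(r^{-2})Ju,\\
\tilde D(\xi\xi u)&=-\mathcal L_\xi^{\,2}e+O(r^{-2})J(\xi u)+O(r^{-4})Ju+O(1)J(\xi u)J(\xi u),
\end{align*}
where the bounds on the coefficients hold in the scale-invariant H\"older norms. The fields $\xi u$ and $\xi\xi u$ vanish on $s(\Delta\minus\{0\})$, because $\xi$ is tangent to the section. Using $r^{-2}\le C|t|^{-1}$ and~\eqref{error}, the first equation gives $\|\xi u\|_{2,\alpha-3}\le C\eps|t|$. The last term of the second equation then has norm at most $C\eps^2|t|^{\alpha/2}$ in $C^1_{\alpha-4}$, and so $\|\xi\xi u\|_{2,\alpha-3}\le C\eps$. Derivatives in $\theta$ are treated in the same way and cost no power of $r$ or $|t|$. In summary,
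\[
\|\p_\theta^{\,m}\xi^lu\|_{C^2_{\alpha-3}(X_t)}\le C\eps|t|^{2-l},\qquad l+m\le2 .
\]

It follows that $u$ and its first derivatives tend to zero along $X_0'\times S^1$, and that its second derivatives are locally bounded there. So $V$ is locally $C^{1,1}$ off the critical circle. The fields $r\xi_j$ have length comparable to 1, and $|t|\le Cr^2$. Hence the derivatives of $v'+u$ in all seven variables satisfy
\[
|\nabla^j(v'+u)|\le C\eps\,r^{1+\alpha-j},\qquad j=0,1,2.
\]
For two points whose distance is less than half the larger value of $r$, the bound with $j=2$ gives the H\"older estimate for $\nabla(v'+u)$. For other pairs, the bound with $j=1$ gives it. Finally, $\chi(P(\theta)+A(\theta)z)$ is $O(\eps)$ in~$C^2$.
\end{proof}

\section{The shape of the nodes when the fibres are small}\label{shape}

We now prove Theorem~B. From the previous sections we retain only $X_t$, $r$, $\chi$ and the extension operator~$E$. Constants are independent of large~$L$.

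Choose a K\"ahler form $\sigma$ on $Z$ which represents the given class on $W$ and is Ricci-flat on~$S$. We omit $f^*$ from forms pulled back from the base. There is a positive form $\beta$ on $\CX$, asymptotic to a multiple of $|t|^{-2}i\,dt\we d\bar t$, such that
\[
3\sigma^2\we\beta=\bigl(1+O(|t|^{-1})\bigr)\mu,\qquad \int_W(3\sigma^2\we\beta-\mu)=0 .
\]
It is obtained by smoothing a multiple of $f_*\mu$. Put $\eps=L^{-2}$ and $\beta_\eps=\beta-\eps\beta'$, where $\beta'$ is a fixed compactly supported form with $\int3\sigma^2\we\beta'=\int\sigma^3$. Then $\eps\sigma+\beta_\eps$ is asymptotically cylindrical, and its volume form differs from $\eps^2\mu$ by an exponentially decaying form of integral zero. By \cite[Theorem 4.1]{HHN} and uniqueness,
\[
\omega':=\eps\omega_L=\eps\sigma+\beta_\eps+\ddb u,\qquad \omega'^3=\eps^2\mu,
\]
for a function $u$ tending to zero at infinity.

The only global estimate that we need is the following. For compact threefolds it is due to Tosatti~\cite{T}.

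\begin{prop}\label{schwarz}
On each compact subset of $W$ we have $L^2\,i\,df\we d\bar f\le C\omega_L$.
\end{prop}

\begin{proof}
We first bound $\osc u$. Let $b=|t|^{-1/2}$. For a fixed large $R$, on $\{|t|\ge R\}$ the forms $\eps\sigma+\beta\pm\ddb b$ are positive. Their volume forms are $(1\pm c|t|^{-1/2}+O(|t|^{-1}))\eps^2\mu$, with $c>0$. So for $\eta>0$ the function $u+b-\eta\log|t|$ has no local maximum in $\{|t|>R\}$, and $u-b+\eta\log|t|$ has no local minimum there. Letting $\eta\to0$, and putting $K=\{|t|\le R\}$, we get
\begin{equation}\label{ends}
\sup_Wu\le\sup_Ku+1,\qquad \inf_Wu\ge\inf_Ku-1 .
\end{equation}
On compact sets $\ddb u\ge-C\sigma$. By~\eqref{ends} and the compactness theorem for quasi-plurisubharmonic functions, $u-\sup u$ is bounded in $L^1_{\rm loc}(W)$.

Let $\ell=c\log(1+|t|^2)$, with $c>0$ so small that $\beta_1=\ddb\ell$ satisfies $2\beta_1\le\beta_\eps$. The form $\vartheta=\eps\sigma+\beta_1$ is K\"ahler on $Z$, with volume comparable to~$\eps^2$. We use the following uniform estimate from \cite{DP,EGZ}. There is $C_1$, independent of $\eps$, such that $\osc v\le C_1$ whenever $\vartheta+\ddb v$ is K\"ahler and its normalized volume form has density of $L^2$ norm at most 2 with respect to $\sigma^3/\int\sigma^3$.

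Let $m=\min(u+\ell)$ and $H=\{u+\ell\le m+C_1\}$. By~\eqref{ends}, $|m-\inf u|\le C$, so $H$ lies in a fixed compact set. We claim that its volume is bounded below, and argue by an auxiliary equation in the manner of~\cite{GPT}. If the volume were small enough, Yau's theorem would give a function $v$ as above with $(\vartheta+\ddb v)^3>\eps^2\mu$ on~$H$. The minimum of $u+\ell-v$ is attained in~$H$. At that point $\omega'\ge\vartheta+\ddb v$, which is a contradiction. So $u\le\inf u+C$ on a set of definite volume in a fixed compact set. With the $L^1$ bound this gives $\osc u\le C$.

Put $\Lambda=\tr_{\omega'}\beta_1$ and $\Delta'=\tr_{\omega'}\ddb$. As $\omega'$ is Ricci-flat, the Chern--Lu inequality gives $\Delta'\log\Lambda\ge-C_2\Lambda$ where $\Lambda>0$. Also $\Delta'u\le3-2\Lambda$. Therefore
\[
\Delta'(\log\Lambda-C_2u)\ge C_2(\Lambda-3).
\]
Since $\Lambda\to0$ at infinity, $\log\Lambda-C_2u$ attains its maximum, and $\Lambda\le3$ there. Hence $\Lambda\le3e^{C_2\osc u}\le C$ everywhere.
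\end{proof}

Next we recall the model metric, constructed independently in \cite{Li1,CR,Sz1}. On $\CX^3$ put $y=\sum z_j^2$ and $\rho=\bigl(|y|^2+(|z|^2+1)^{1/2}\bigr)^{1/2}$.

\begin{thrm}[{see \cite[\S2.3]{Li2}}]\label{model}
There is a smooth strictly plurisubharmonic function $\Phi$ on $\CX^3$ with $(\ddb\Phi)^3=\frac32\prod i\,dz_j\we d\bar z_j$, whose metric is uniformly equivalent to $|dy|^2+(1+|z|)^{-1}|dz|^2$, such that
\[
\bigl|\nabla^j\bigl(\Phi-\tfrac12|y|^2-(|z|^2+\rho)^{1/2}\bigr)\bigr|\le C\rho^{-1/2}(1+|z|)^{-j/2},\qquad j=0,1,2 .
\]
\end{thrm}

For $g\in SO(3)$, the functions $\Phi\circ g$ and $\Phi$ solve the same Monge--Amp\`ere equation, and their difference tends to zero at infinity. By the maximum principle they are equal. So $\ddb\Phi(0)$ is a multiple of the standard Hermitian form. Moreover, $\Psi=\Phi-\frac12|y|^2-|z|$ satisfies
\begin{equation}\label{Psi}
|z|^{-1}|\Psi|+|z|^{-1/2}|d\Psi|+|\ddb\Psi|\le C\bigl(|y||z|^{-2}+|z|^{-5/4}\bigr),\qquad |z|\ge2 .
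\end{equation}
This follows from Theorem~\ref{model}, using $|z|^{1/2}\le\rho\le C(|y|+|z|^{1/2})$, $|d\rho|\le C$ and $|\ddb\rho|\le C/\rho$.

\medskip
{\it An approximate solution.}
Let $p\in X_0$ be the node. The orbifold $X_0$ has a Ricci-flat K\"ahler metric in the class of~$\sigma$ \cite[\S6.5]{J}. On the uniformizing cover $\CX^2$, its local potential is smooth and even. Modulo pluriharmonic terms, it is a Hermitian form plus terms of order four. We change the Morse coordinates by an element of $SO(3,\CX)\cong PSL(2,\CX)$ and a dilation, rescaling $f$ accordingly, so that the Hermitian form becomes~$|z|$. Using the operator $E$, we extend the metric to a form $\hat\sigma=\sigma+\ddb\hat\psi$ on a punctured neighbourhood of $X_0$, such that near $p$
\[
\hat\sigma=\ddb(|z|+\psi),\qquad |\nabla^j\psi|\le C_j|z|^{2-j}.
\]

Let $\mu_p$ be the constant form which agrees with $\mu$ at~$p$. Define $\delta$, a constant multiple of $L^{-2/3}$, by $L^2\mu_p=\frac32\delta^{-3}\prod i\,dz_j\we d\bar z_j$, and put $w=\delta^{-3/2}f$. Along $X_0\minus\{p\}$ we have
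\begin{equation}\label{volume}
\tfrac32\,i\,dw\we d\bar w\we(\ddb|z|)^2=L^2\mu_p,\qquad \tfrac32\,i\,dw\we d\bar w\we\hat\sigma^2=L^2\mu .
\end{equation}
The first identity, in the chart, is a calculation on~$\CX^2$. In the second, the two sides have constant ratio by Ricci-flatness, and the ratio is found by letting $z\to0$.

Put $\Phi_\delta(z)=\delta\Phi(z/\delta)$ and $\Psi_\delta(z)=\delta\Psi(z/\delta)=\Phi_\delta-\frac12|w|^2-|z|$. Let $\chi$ have small fixed support, and let $\chi_\delta$ be a rescaled cut-off function equal to 1 for $|z|\le\delta$ and to 0 for $|z|\ge2\delta$. On the region $|w|\le\delta^{-1/4}$, that is $|t|\le\delta^{5/4}$, define
\[
\omega_1=\hat\sigma+\tfrac i2dw\we d\bar w,\qquad \omega_0=\omega_1+\ddb(\chi\Psi_\delta-\chi_\delta\psi).
\]
Near $p$ we have $\omega_0=\ddb(\Phi_\delta+(1-\chi_\delta)\psi)$. So $\omega_0$ is smooth, and it equals $\ddb\Phi_\delta$ for $|z|\le\delta$.

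We measure forms with the metric $|dw|^2+(r+\delta)^{-1}\sigma$. Then $\ddb((1-\chi_\delta)\psi)=O(r)$. By~\eqref{Psi}, $\Theta=\ddb(\chi\Psi_\delta)$ is bounded and is $O(\delta^{5/4}r^{-2})$ for $r\ge2\delta$. Hence $\omega_0$ is K\"ahler and uniformly equivalent to this metric. In particular, $|dw|_{\omega_0}$ is bounded above, and it is bounded below where $r\ge c\delta$, for each fixed $c>0$.

\begin{lemma}\label{ricci}
The function $h$ defined by $\omega_0^3=e^hL^2\mu$ satisfies $|h|\le C\min\{r,\delta^{5/4}r^{-1}\}$.
\end{lemma}

\begin{proof}
Outside a fixed neighbourhood of $p$, \eqref{volume} and the bound on $\Theta$ give $h=O(\delta^{5/4})$. Near $p$ we have $h=O(r)$, because $(\ddb\Phi_\delta)^3=L^2\mu_p$. This suffices for $r\le2\delta$.

For $r\ge2\delta$, write $\omega_0=\omega_c+\Theta+\ddb\psi$, with $\omega_c=\ddb(\frac12|w|^2+|z|)$. Since $(\omega_c+\Theta)^3=L^2\mu_p$ and $\omega_c+\ddb\psi=\omega_1$,
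\[
\frac{\omega_0^3-L^2\mu}{L^2\mu_p}=\frac{\omega_1^3-\omega_c^3-L^2(\mu-\mu_p)}{L^2\mu_p}+O(r|\Theta|).
\]
In the first term on the right, $\hat\sigma^3-(\ddb|z|)^3$ contributes $O(\delta^3r^{-2})$. The rest of that term is a function independent of $\delta$ which is $O(r)$, has bounded Euclidean gradient, and vanishes on $X_0$ by~\eqref{volume}. It is therefore $O(|t|/r)$. Each of these errors is $O(\delta^{5/4}r^{-1})$.
\end{proof}

The part of $X_t$ on which $r$ is comparable to a number $s$ has measure $O(s^2)$ for $\Omega_t\we\bar\Omega_t$. Summing over dyadic $s$ gives
\begin{equation}\label{hbounds}
\sup|h|\le C\delta^{5/8},\qquad \int_{X_t}h^2\,\Omega_t\we\bar\Omega_t\le C\delta^{5/2}|\log\delta| .
\end{equation}

\medskip
{\it Estimates on the fibres.}
Write $\omega=\omega_L=\omega_0+\ddb v$. On each smooth fibre define $G$ by $\omega^2=G\omega_0^2$, and put
\[
I(w)=\int_{X_t}v\,(\omega_0^2-\omega^2)=\int_{X_t}i\p v\we\bar\p v\we(\omega+\omega_0)\ge0 .
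\]
If $|w|\ge\delta^{1/2}$, then $r\ge\delta$ on the whole fibre. There $\omega_0^2\we i\,dw\we d\bar w$ is comparable to $\omega_0^3$, whereas $\omega^2\we i\,dw\we d\bar w\le C\omega^3$ by Proposition~\ref{schwarz}. So $G\le C$ on these fibres.

\begin{lemma}\label{fibre}
For $\delta^{1/2}\le|w|\le\delta^{-1/4}$ and $q>2$,
\[
I\le C\|G-1\|^2_{L^2(X_t)},\qquad \osc_{X_t}v\le C_q\|G-1\|_{L^2(X_t)}^{2/q}.
\]
\end{lemma}

\begin{proof}
The fibres satisfy a uniform inequality $\|\zeta-\bar\zeta\|_{L^4}\le C\|d\zeta\|_{L^2}$, where $\bar\zeta$ is the mean of~$\zeta$. Indeed, $X_t$ is a chain of overlapping connected pieces $Y_0,Y_1,\dots$, with $r$ comparable to $2^{-j}$ on~$Y_j$. Rescaled by $2^{j/2}$, these pieces form a precompact family. If $\zeta_j$ is the mean over $Y_j$, then
\[
\|\zeta-\zeta_j\|_{L^4(Y_j)}+2^{-j/2}|\zeta_j-\zeta_{j-1}|\le C\|d\zeta\|_{L^2(Y_j\cup Y_{j-1})} .
\]
Summing, with Young's inequality for sequences, gives the uniform inequality.

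The first estimate now follows from
\[
\|dv\|^2_{L^2}\le CI=C\int(v-\bar v)(1-G)\,\omega_0^2 .
\]
For the second, let $k$ be at least the median of $v$, and put $A_k=\{v>k\}$. Integration by parts gives
\[
\|d(v-k)_+\|^2_{L^2}\le C\int(v-k)_+|G-1|\,\omega_0^2 .
\]
Hence, for $l>k$,
\[
(l-k)|A_l|^{1/4}\le C\|G-1\|_{L^q}|A_k|^{3/4-1/q}.
\]
Since $3-4/q>1$, De Giorgi's iteration bounds $\sup v$ by the median plus $C_q\|G-1\|_{L^q}$. The same argument bounds $\inf v$. Finally $\|G-1\|_{L^q}\le C\|G-1\|_{L^2}^{2/q}$, as $G$ is bounded.
\end{proof}

\begin{lemma}\label{energy}
The integral of $\|G-1\|^2_{L^2(X_t)}$ over $\delta^{1/2}\le|w|\le1$ is $O(\delta^{5/2}|\log\delta|)$.
\end{lemma}

\begin{proof}
For a compactly supported function $\zeta(w)$, integration by parts gives
\begin{equation}\label{identity}
\int\zeta\,(\omega^2\we\omega_0+\omega\we\omega_0^2-\omega^3-\omega_0^3)
=\int\zeta\,\ddb v\we(\omega_0^2-\omega^2)=\int_\CX I\,\ddb\zeta .
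\end{equation}
Write the eigenvalues of $\omega$ relative to $\omega_0$ as $e^{-h/3}x_j$, so that $x_1x_2x_3=1$. Put $\Sigma=\sum(x_j+x_j^{-1}-2)$. The bracket on the left of~\eqref{identity}, divided by $\omega_0^3$, is
\[
e^{-h/3}\Bigl(\tfrac13\sum x_j-1\Bigr)+e^{-2h/3}\Bigl(\tfrac13\sum x_j^{-1}-1\Bigr)-(1-e^{-h/3})(1-e^{-2h/3})\ \ge\ \tfrac16\Sigma-h^2 .
\]
The value of $G$ lies between the least and the greatest product of two eigenvalues. So $(G-1)^2\le C(\Sigma+h^2)$ wherever $G$ is bounded.

Let $\zeta_0$ be a smooth positive function equal to 1 on the unit disc and to $e^{-|w|}$ for $|w|\ge2$. For a small fixed $\kappa>0$, let $\zeta$ be $\zeta_0(\kappa w)$, cut off between $|w|=\frac12\delta^{-1/4}$ and $|w|=\delta^{-1/4}$. Its Laplacian vanishes on the unit disc. Elsewhere it is at most $C\kappa^2\zeta$, apart from a term in the cut-off region which is smaller than any power of~$\delta$. Put $\mathcal I=\int_{|w|\ge\delta^{1/2}}\zeta\,\|G-1\|^2_{L^2(X_t)}$. By \eqref{identity}, \eqref{hbounds} and Lemma~\ref{fibre},
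\[
\mathcal I\le C\kappa^2\mathcal I+C_\kappa\,\delta^{5/2}|\log\delta| .
\]
Choosing $\kappa$ with $C\kappa^2\le\frac12$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemma~\ref{energy}, there is $R\in[\delta^{1/5},2\delta^{1/5}]$ such that the mean of $\|G-1\|_{L^2(X_t)}^2$ over the circle $|w|=R$ is $O(\delta^{21/10}|\log\delta|)$. Take $2<q<\frac{21}{10}$ in Lemma~\ref{fibre}. By Jensen's inequality, the mean of $\osc_{X_t}v$ over this circle is $o(\delta)$. Let $H_+$ and $H_-$ be the harmonic functions on the disc $|w|\le R$ with boundary values $\max_{X_t}v$ and $\min_{X_t}v$. By Harnack's inequality, $0\le H_+-H_-=o(\delta)$ on $|w|\le R/2$.

Let $\zeta_1$ be a compactly supported function on $\CX^3$ equal to $|z|^2$ near the origin, and put $b=C_3|w|^2+\delta\zeta_1(z/\delta)$. For a large fixed $C_3$ we have $|\ddb b|\le C$ and $\tr_{\omega_0}\ddb b\ge c>0$. Also $|b|\le CR^2$ over the disc. By~\eqref{hbounds}, if $\eta$ is a large fixed multiple of $\delta^{5/8}$, the forms $\omega_0\pm\eta\ddb b$ are positive and
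\[
(\omega_0-\eta\ddb b)^3<\omega^3<(\omega_0+\eta\ddb b)^3 .
\]
So $v-H_++\eta b$ has no interior maximum over the disc, and $v-H_--\eta b$ has no interior minimum. Since $\eta R^2=O(\delta^{41/40})$, we conclude that $v-H_-=o(\delta)$ over $|w|\le R/2$.

This region contains the ball $|z|\le\delta$, on which $\omega=\ddb(\Phi_\delta+v-H_-)$. In the coordinates $z/\delta$, we have therefore shown that
\[
\delta^{-1}\omega=\ddb(\Phi+v_\delta)\quad\text{on the unit ball},\qquad \sup|v_\delta|\to0 .
\]
The volume form of $\delta^{-1}\omega$ is $|k_\delta|^2(\ddb\Phi)^3$, where $k_\delta$ is holomorphic and tends to~1. A holomorphic change of coordinates tending to the identity makes $k_\delta=1$.

By Savin's small perturbation theorem~\cite{Sa}, a solution of the complex Monge--Amp\`ere equation which is $C^0$-close to a fixed smooth strictly plurisubharmonic solution is $C^2$-close to it on a smaller ball. (Sz\'ekelyhidi~\cite{Sz2} uses the theorem in this way for the same model.) Hence $\delta\,\omega_L(p)\to\ddb\Phi(0)$ in the coordinates~$z$. The limit is a multiple of the standard Hermitian form, for which the node is round.
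\end{proof}

This completes the proof of the Main Theorem.

\section{The H\"older exponent}\label{sharp}

We return to the setting of Theorem~A. The form $\eta$ below may be cut off away from $X_0$, so the result applies also to closed $G_2$-structures on~$M$.

\begin{prop}\label{sharpness}
Let $p$ be wide and $\alpha'>\gamma(p)-1$. There is a 2-form $\eta$ on $U$, vanishing near $p$, with the following property. For all small $s\ne0$, the singular fibres constructed in Theorem~A for $\phi_0+s\,d\eta$ are not images of $X_0$ under any $C^{1,\alpha'}$ diffeomorphism of the ambient manifold.
\end{prop}

\begin{proof}
Decreasing $\alpha'$, we may assume that $\nu=1+\alpha'$ is less than 2 and is not the degree of a homogeneous harmonic function on the cone. Fix such a function $a_\gamma\neq0$ of degree $\gamma=\gamma(p)$.

Let $\varrho$ be a smooth compactly supported 4-form on $X_0'$ with integral zero. The equation $\ddb a\we\omega=\varrho$ has a bounded solution, unique up to a constant. Affine functions of $z$ are harmonic on~$X_0'$. So by~\cite{LM}, near $p$ the solution is the sum of an affine function, homogeneous harmonic functions on the cone with degrees in $[\gamma,\nu)$, and a term $O(r^\nu)$. The coefficient $\ell(\varrho)$ of $a_\gamma$ is a continuous linear functional of~$\varrho$. It is non-zero, as one sees by cutting off a local harmonic function on $X_0'$ with leading term~$a_\gamma$.

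Suppose that $\ell(\ddb\eta)=0$ for all compactly supported real $(1,1)$-forms $\eta$ on~$X_0'$. Then $\ell$ is represented by a pluriharmonic distribution. As $H^1(X_0';\RE)=0$, this is the real part of a holomorphic function, hence constant, and so $\ell=0$. This is a contradiction. Choose $\eta$ with $\ell(\ddb\eta)\ne0$, and extend it to $U$ so that it vanishes near~$p$.

Let $V_s=\chi(P_s+A_sz)+v_s$ be the field $V^0$ of \S\ref{singular} for $\phi_0+s\,d\eta$, and let $X^s$ be the resulting singular fibre. The derivative $\dot V$ at $s=0$ satisfies $D\dot V=-d\eta$. By~\eqref{ag}, $a=d\theta(\dot V)$ then satisfies $\ddb a\we\omega=-\ddb\eta$. By the choice of $\eta$, the function $d\theta(\dot v)$, which differs from $a$ by an affine function near $p$, is not $O(r^\nu)$.

Let $\theta=l_s(z)$ be the equation of the affine hyperplane $P_s+(1+A_s)\CX^3$, which is spanned by the tangent cone of~$X^s$. Put $u_s=\theta-l_s(z)$ on $X^s$, and pull it back to $X_0'$. Then $u_s=(d\theta-dl_s)(v_s)$, so $u_s/s\to d\theta(\dot v)$. Near its node, $X^s$ is minimal for the product metric. So $\theta$ is harmonic on it, and $\Delta u_s=O(s)$. The induced metric differs from that of $X_0'$ by $O(s)$ in the scale-invariant norms.

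If $X^s$ is a $C^{1,\alpha'}$ image of $X_0$, then $u_s=O(r^\nu)$. As $\nu<2$ is not an indicial root, the weighted estimate for the Laplacian near $p$ gives $|u_s|\le C|s|r^\nu$, with $C$ independent of small~$s$. If this happened along a sequence $s\to0$, we would have $d\theta(\dot v)=O(r^\nu)$, a contradiction.
\end{proof}

\end{document}
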